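\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ver}{\mathrm{Ver}_p}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\FP}{\mathrm{FPdim}}
\newcommand{\cas}{\mathrm{cas}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\m}{\mathfrak m}
\newcommand{\sect}[1]{\bigskip\goodbreak\centerline{\bf #1}\nopagebreak\medskip}
\newcommand{\st}[2]{\medskip\noindent{\bf #1}. {\it #2}\medskip}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\step}[1]{\medskip\noindent{\it #1}.}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Semisimple algebraic tensor categories in positive characteristic}

\bigskip\noindent
Let $k$ be an algebraically closed field. As in [W], an algebraic tensor category over $k$ is a symmetric tensor category generated by one object, whose tensor powers have at most exponentially growing length. In characteristic zero it is a category of representations of a supergroup [D]. Weissauer [W, theorem 6] showed that it is semisimple exactly if the supergroup is a semidirect product of an ordinary reductive group with a product of groups $Spo(1,2r)$.

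We study the same question in characteristic $p$. The cases $p=2,3$ are settled in [CEO1], so let $p\geq5$. Super vector spaces must then be replaced by the Verlinde category $\Ver$, with simple objects $L_1=\one,L_2,\dots,L_{p-1}$.

\st{Theorem 1}{{\rm([CEO1])} Every semisimple algebraic tensor category over $k$ has the form $Rep(G,\phi)$, for an affine group scheme $G$ of finite type in $\Ver$ and a homomorphism $\phi$ from the fundamental group of $\Ver$ to $G$.}

Call $G$ {\it reductive} if all its representations in $\Ver$ are semisimple. These representations form the category $Rep(G,\phi)\boxtimes\Ver$, so this means that $Rep(G,\phi)$ is semisimple. The role of the orthosymplectic series is played by the set ${\cal S}_p$ of isomorphism classes of reductive groups of height one with simple nonabelian Lie algebra.

Coulembier, Etingof and Ostrik conjectured that all members of ${\cal S}_p$ come from simple algebraic groups of Coxeter number less than $p$ [CEO2, conjecture 4.1]. As a weaker statement they conjectured that the members of ${\cal S}_p$ have bounded size [CEO2, conjecture 1.4]. Both were announced there for $p=5$. Newton [N] has since classified the Lie algebras of length at most three, and disproved the first conjecture by an example for $p=29$ coming from $E_8$. Etingof and Hu [EH] computed the cohomology of the Lie algebras in question. To our knowledge no bound on their size was known for any $p\geq7$. We show

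\st{Theorem 2}{The set ${\cal S}_p$ is finite, and each of its members $S$ satisfies
$$\FP\, Lie(S)\ \leq\ \tfrac52(p^2-1)\ .$$
A group of finite type in $\Ver$ is reductive if and only if it is a semidirect product of a product of members of ${\cal S}_p$ with an ordinary linearly reductive group scheme.}

The order $p^2$ is optimal. Indeed $\mathfrak{sl}(L_{(p-1)/2})$ occurs, and its Frobenius--Perron dimension is asymptotic to $p^2/\pi^2$. The shape of the decomposition is already visible in [CEO2, \S1.4, \S3.5]; what is new is the finiteness and the bound. By the implications proved in [CEO2, \S1.4, \S3.6] we obtain

\st{Corollary 1}{Conjectures 1.2, 1.3 and 1.4 of {\rm[CEO2]} hold for all $p$. In particular there is a constant $A_p$ with the following property. Let $V$ be a finite dimensional representation of any group over $k$, let $d_n$ count the indecomposable summands of $V^{\otimes n}$ of dimension prime to $p$, and suppose $\delta=\lim d_n^{1/n}\neq0$. Then $\liminf d_n/\delta^n\geq e^{-A_p\delta}$.}

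The exponent obtained in [CEO2] was quadratic in $\delta$, and a linear one is best possible.

Theorem 2 is deduced from a more precise result. Let $t$ denote the split Casimir operator of the Killing form, which will be shown to be nondegenerate.

\st{Theorem 3}{Let $\g=L_{m_1}\oplus\dots\oplus L_{m_r}$ be the Lie algebra of a member of ${\cal S}_p$. There are $\alpha,\beta,\gamma\in\mathbb F_p\setminus\{0,-1\}$ with $\alpha+\beta+\gamma=-\frac12$ such that $(t-\alpha)(t-\beta)(t-\gamma)=0$ on $S^2\g/\one$ and
$$\sum_{i=1}^r(p-m_i)\ =\ \sum_{j=1}^{p-1}\ \prod_{a=\alpha,\beta,\gamma}\frac{\sin(2\pi j(a+1)/p)}{\sin(2\pi ja/p)}\ .$$}

Up to scaling, these are the parameters which Vogel [Vo] attached to complex simple Lie algebras. In that setting the product of sines is Westbury's formula [We] for the quantum dimension of $\g$. We have no root system at our disposal. Instead we lift the representation category to a braided category in characteristic zero (theorem 4) and study the braid group $B_3$ there, using a semisimplicity theorem of Godfard [G].

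We do not decide which triples occur, nor whether the triple determines $\g$. We list ${\cal S}_7$ at the end, but for $p\geq11$ an explicit list remains open.

\sect{Groups of height one}

Formulas written with elements stand for identities of morphisms. The $L_m$ with odd $m$ span a tensor subcategory $\Ver^+$. We use the following known facts.

\begin{itemize}
\item For $2\leq m\leq p-2$ the objects $S^{p-m}L_m$ and $\Lambda^mL_m$ are invertible, and all higher powers vanish [EOV].
\item Groups $G$ of finite type are equivalent to Harish-Chandra pairs $(G_0,Lie(G))$ [V1]. Here $G_0$ is the underlying ordinary group scheme, and $Lie(G_0)$ is the sum of the trivial summands of $Lie(G)$.
\item Closed subgroups of reductive groups are reductive [CEO2, \S3.5].
\item The fundamental group of $\Ver^+$ is connected, with Lie algebra $\mathfrak{sl}(L_2)\cong L_3$ [V2]. This Lie algebra acts nontrivially on $L_m$ for $2\leq m\leq p-2$.
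\end{itemize}

A finite group has {\it height one} if ${\cal O}(G)^*$ is generated by $Lie(G)$. Examples are Frobenius kernels, and the groups $\exp(\mathfrak a)$ attached to pairs $(1,\mathfrak a)$. For $Y\in\Ver$ let $\bar SY$ be the quotient of $SY$ by the $p$-th powers of the elements of $\Hom(\one,Y)$.

\st{Lemma 1}{a) For $m\leq p-2$ the de Rham and the Koszul differential on $\bar SL_m\otimes\Lambda L_m$ have as cohomology the constants and the top term. The latter is invertible, of form degree $m$ and total degree $p$. For $m=p-1$ the de Rham cohomology consists of the constants.

b) Let $G$ have height one, Lie algebra $\g$ and augmentation ideal $J\subset{\cal O}(G)$. Any section of $J\to J/J^2=\g^*$ induces an isomorphism of algebras $\bar S\g^*\cong{\cal O}(G)$.}

\pf a) The anticommutator of the two differentials is the total degree. For $m\leq p-2$ this degree is at most $p$, and only the top term attains $p$. For $m=p-1$ there is a single odd coordinate $\xi$, and $d(\xi\,d\xi^j)=d\xi^{j+1}$.

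b) For $x\in\Hom(\one,J)$ all derivations kill $x^p$, so $x^p=0$. We get a surjection of graded Hopf algebras $\bar S\g^*\to gr\,{\cal O}(G)$. The lowest part of its kernel is primitive of degree at least two. But $\bar S\g^*$ is a tensor product of Hopf algebras $\bar SL_m$ living in degrees less than $p$, so its primitive elements have degree one. QED

\medskip
The next lemma extends a result of [EH] from $\Ver^+$ to $\Ver$, and uses their comparison with de Rham cohomology.

\st{Lemma 2}{Let $G$ be reductive of height one. The center of $\g=Lie(G)$ is the sum of its trivial summands. It has a complement which is a direct sum of simple ideals, involving only $L_m$ with $m$ odd and $3\leq m\leq p-2$. The graded object $(\Lambda\g^*)^G$ is that of an exterior algebra with one generator $\one$ of degree $m$ for each summand $L_m$ of $\g$. It equals the cohomology of the left invariant forms.}

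\pf By Cartan's homotopy formula $G\times G$ acts trivially on the de Rham cohomology $H$ of $G$. Taking invariants is exact, so $H$ is computed by the left invariant forms, and also by the biinvariant forms $(\Lambda\g^*)^G$. Inversion acts on biinvariant $j$-forms by $(-1)^j$ and commutes with $d$. Hence $H^j=(\Lambda^j\g^*)^G$, with inversion acting by $(-1)^j$.

In lemma 1b) choose the section so that inversion acts on it by $-1$. By lemma 1a) and the K\"unneth formula each summand $L_m$ with $m\leq p-2$ gives a class in $H^m$ on which inversion acts by $(-1)^p$. So $m$ is odd. The class is invertible and lies in $\Ver^+$, hence is $\one$.

By complete reducibility $\g$ is the sum of its center and of simple ideals. The center is dual to $H^1$, so it is exactly the sum of the trivial summands. Finally let $L_{p-1}$ lie in a simple ideal. None of the objects $L_{p-1}\otimes L_m=L_{p-m}$, for $L_m$ in that ideal, occurs in the ideal. So $L_{p-1}$ would be central, which is impossible. QED

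\sect{The Casimir operator}

Until the last section fix $G\in{\cal S}_p$, with Lie algebra $\g=\bigoplus_{i=1}^rL_{m_i}$.

\st{Lemma 3}{All derivations of $\g$ are inner, and $L_3$ occurs in $\g$ exactly once. The Killing form is nondegenerate. The invariants in $\Lambda^3\g$ are the multiples of $\omega=([\,,],\,)$, and $\Lambda^4\g$ has no invariants.}

\pf A $G$-complement of $\g$ in $Der(\g)$ commutes with $\g$, so it is zero. The action of $\mathfrak{sl}(L_2)$ therefore gives an embedding $L_3\to\g$. By lemma 2 the multiplicity of $L_3$ is the dimension of the space of invariant $3$-forms, and there are no invariants in degrees $1,2,4$.

Since $H^1=H^2=0$, the map $d$ identifies $\g^*$ with the closed $2$-forms on $\g$. Contracting an invariant $3$-form with $x$ gives a closed $2$-form. So each invariant $3$-form is $(x,[y,z])$ for an invariant bilinear form $(\,,)$. By Schur's lemma such a form is unique up to a scalar and nondegenerate. It is symmetric because $\g$ is perfect.

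By semisimplicity $\Hom_G(\one,\Lambda^3\g)$ and $\Hom_G(\Lambda^3\g,\one)$ are in perfect duality, so $(\omega,\omega)\neq0$. Up to sign this is the trace of the Killing form with respect to $(\,,)$. Hence the Killing form is nonzero. QED

\medskip
Let $T$ be the tensor category generated by $\g$ inside the representations of $G$. Its Tannaka group is generated in $Aut(\g)$ by $G$ and the fundamental group of $\Ver^+$. It is connected, and $Aut(\g)^0=G$ by lemma 3. So the Tannaka group is $G$. Thus $T$ is a fusion category, ${\cal O}(G)=\bigoplus Y^*\otimes Y$ with $Y$ running over its simple objects, and $\g$ acts nontrivially on every simple $Y\neq\one$. Simple objects of $T$ have nonzero dimension in $k$.

We use the Killing form $(\,,)$ and write $\sum e_i\otimes e^i$ for its inverse. The Casimir element acts on a simple object $Y$ by a scalar $\cas(Y)$, and $\cas(\g)=1$. The operator $t=\sum e_i\otimes e^i$ acts on a summand $Y$ of $\g\otimes\g$ by $\frac12\cas(Y)-1$.

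Put $\delta(x)=\sum e_i\otimes[e^i,x]$, and let $I$ be the idempotent $\delta\circ[\,,]$. The Jacobi identity gives
\begin{equation}\label{jac}
\Lambda^2\g=\g\oplus X,\qquad t=-\tfrac12I\ \text{ on }\Lambda^2\g,
\end{equation}
where $X$ is the kernel of the bracket. So the Casimir element acts on $X$ by $2$. In particular $\Hom(\one,\Lambda^2\g\otimes\g)=k\omega$.

\st{Lemma 4}{Every complex character $\chi$ of the Grothendieck ring $K(T)$ has values in $\mathbb Z[\zeta_p]$, and
$Tr_{\mathbb Q(\zeta_p)/\mathbb Q}\,\chi(\g)=\sum_i(p-m_i)$.}

\pf Let $Y\in T$ have length $l$ in $\Ver^+$. The de Rham complex of $\bar SY$ lies in $T$, and $G$ acts trivially on its cohomology by Cartan's formula. Lemma 1a) gives
$$\sum_j[\bar S^jY]u^j\cdot\sum_j[\Lambda^jY](-u)^j=(1-u^p)^l\qquad\text{in }K(T)[u].$$
So $\chi$ maps the second factor to $\prod_{a\bmod p}(1-\zeta_p^au)^{\mu_a}$, and $\chi(Y)=\sum\mu_a\zeta_p^a$.

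Take $Y=\g$. The top exterior power is invertible, so $\sum\mu_a=\sum m_i$. At $u=1$ the first factor becomes $\chi({\cal O}(G))=\sum|\chi(Y)|^2\neq0$, so $\mu_0=r$. The trace is $p\mu_0-\sum\mu_a$. QED

\sect{Lifting to characteristic zero}

A lift of $T$ to a complete local ring $R$ with residue field $k$ consists of associativity and braiding matrices over $R$ which satisfy the pentagon and hexagon axioms and reduce to those of $T$. Rigidity is then automatic.

\st{Theorem 4}{The category $T$ lifts to a ribbon category over a complete discrete valuation ring $R$ of characteristic zero. All $\cas(Y)$ lie in $\mathbb F_p$, and there is a primitive $p$-th root of unity $q\in R$ such that the twists are $\theta_Y=q^{2\cas(Y)}$.}

The lifting theorem of [ENO, \S9] does not apply, since $T$ has global dimension zero. We use the same obstruction theory, and count equations instead of proving that obstructions vanish. The treatment of the hexagons follows Drinfeld [Dr].

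Put $U={\cal O}(G)^*$. The natural endomorphisms of the $n$-fold tensor product form the space $D^n=\Hom(\one,U^{\otimes n})$. The Davydov--Yetter differential on $D^\bullet$ is the cobar differential of $U$. Hence $H^n(D)=\Hom(\one,E^n)$, where $E^n$ is dual to $Tor_n^{{\cal O}(G)}(\one,\one)$.

\st{Lemma 5}{The map $\Lambda^n\g\to E^n$ is bijective for $n\leq3$. For $n=4$ it is injective with cokernel of length one. Hence $H^1(D)=H^2(D)=0$, $H^3(D)=k\omega$ and $\dim H^4(D)\leq1$.}

\pf Antisymmetrization kills coboundaries, which proves injectivity. By lemma 1a) the Koszul complex of $L_m$ is the beginning of a minimal resolution over $SL_m$. It gives $Tor_j=\Lambda^jL_m$ for $j\leq m$, and $Tor_{m+1}=\one$. Now compare lengths, using the K\"unneth formula and the fact that exactly one $m_i$ equals $3$. QED

\medskip\noindent{\it Proof of theorem 4}. A deformation problem with tangent space of dimension $a$ and obstruction space of dimension at most $b$ has a versal ring with $a$ variables and $b$ relations. For the associativity constraint these spaces are $H^3(D)$ and $H^4(D)$. So there is a versal family over $R_1=W(k)[[x]]/(f_1)$.

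\step{Braidings} The braidings on this family which lift the symmetry are represented by a complete local $R_1$-algebra $R_2$. Consider the double complex $D^{i,j}=D^{i+j}$ for $i,j\geq1$, with cobar differentials $d'$ in the first $i$ and $d''$ in the last $j$ variables. By lemma 5 its total cohomology is $\Hom(\one,\g\otimes\g)=kt$ in degree two, and $k\omega\oplus k\omega$ in degree three. The relative tangent space of $R_2$ is $kt$.

Given a small extension, lift the braiding $c$ arbitrarily. Suppressing associators, write
$$c_{YZ,W}=c_{Y,W}c_{Z,W}\,(1+h'(Y,Z;W)),\qquad c_{Y,ZW}=c_{Y,W}c_{Y,Z}\,(1+h''(Y;Z,W)).$$
Expand each of the braidings of $3$ past $1$, of $1$ past $3$, and of $2$ past $2$ objects in two ways. This gives $d'h'=0$, $d''h''=0$ and $d''h'=d'h''$. Another choice of $c$ changes $(h',h'')$ by a coboundary. So we may assume $(h',h'')=(\lambda'\omega,\lambda''\omega)$.

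By naturality of $c$, each of $h',h''$ computes the defect of the Yang--Baxter equation. Comparing the two results,
$$h'(Y,Z;W)-h'(Z,Y;W)=h''(Y;W,Z)-h''(Y;Z,W).$$
Thus $\lambda''=-\lambda'$, and the obstruction lies in a line. Therefore
$$R_2=W(k)[[x,y]]/(f_1,f_2)$$
has Krull dimension at least one. Normalizing a one dimensional quotient domain, we get a lift over a complete discrete valuation ring $(R,\m)$ which is finite over the image of $R_2$.

\step{The twist} The two Drinfeld isomorphisms $Y\to Y^{**}$ differ by a natural automorphism congruent to $1$. Its square root $\theta\equiv1$ is a ribbon twist, with $\theta_{Y\otimes Z}=c^2(\theta_Y\otimes\theta_Z)$.

The $\theta_Y$ are roots of unity, by the following form [E] of Vafa's argument. Let $\ell:1+\m\to\mathbb R$ be a homomorphism. For an automorphism $f\equiv1$ of $Z$ put
$$Det(f)=\sum_Y\FP(Y)\,\ell\bigl(\det f|_{\Hom(Y,Z)}\bigr).$$
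By the hexagon axiom $Z\mapsto Det(c^2_{Y,Z})$ is a derivation of $K(T)\otimes\mathbb R$ at the character $\FP$. It vanishes, since this algebra is semisimple. Then $Z\mapsto Det(\theta_Z)$ is such a derivation as well. So $\ell(\theta_Y)=0$ for all $\ell$.

\step{The characteristic of $R$} Suppose $R=k[[s]]$. Then $1+\m$ is torsion free, so $\theta=1$ and $c^2=1$. The lowest order term of $R_2\to R$ is a nonzero tangent vector along which $c^2=1$. Antisymmetrizing the linearized hexagon shows that three times the class of its associator vanishes. So its $x$-coordinate is zero, and it has the form $c(1+\varepsilon\lambda t)$ with $\lambda\neq0$. The square of this is $1+2\varepsilon\lambda t\neq1$, a contradiction.

Thus $R$ has characteristic zero. Moreover $c^2\neq1$. Otherwise $\FP(\g)$ would be an integer by [D], whereas the numbers $\FP(L_m)$, $m$ odd, are linearly independent over $\mathbb Q$.

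\step{The order of the twists} Let $\hbar$ generate the ideal of the matrix entries of $c^2-1$. The reduction of $(c^2-1)/\hbar$ is a nonzero cocycle in $D^{1,1}$. After rescaling $\hbar$ we have $c^2\equiv1+\hbar t$ modulo $\hbar\m$. Since $H^1(D)=0$, a tensor automorphism of the identity modulo $\hbar\m$ which is congruent to $1$ is trivial. Hence
$$\theta_Y\equiv1+\tfrac12\hbar\,\cas(Y)\pmod{\hbar\m}.$$

Write $V$ for the lift of $\g$, and let $q\equiv1$ be the square root of $\theta_V$. Then $q$ and all $\theta_Y$ have $p$-power order, and $q-1$ divides $\theta_Y-1$. So $\theta_Y=q^{2j_Y}$ for integers $j_Y$ which reduce to $\cas(Y)$.

Let $d_Y$ be the dimension of the lift of $Y$, and put $d=d_\g$. The braiding acts on a summand $Y$ of $V\otimes V$ by $\pm q^{j_Y-2}$, according as $Y$ comes from $S^2\g$ or $\Lambda^2\g$. Its trace is $\theta_Vd$, so
$$\sum_Y\pm d_Y\,q^{j_Y}=q^4d\ .$$
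Suppose $q$ has order greater than $p$. Then $1,q,\dots,q^{p-1}$ are linearly independent over $\mathbb Q(q^p)$, and this field contains all $d_Y$ by lemma 4. So we may separate the identity according to $j_Y\bmod p$, and then reduce modulo $\m$. The result is $\tr((12)f(t))=f(1)\dim\g$ for every polynomial $f$. But $\tr(t^2)=\dim\g$, so (\ref{jac}) gives $\tr((12)t^2)=\frac12\dim\g$. This is a contradiction. QED

\medskip
In particular $c$ acts by $\pm q^{2a}$ on the lift of the $a$-eigenspace of $t$ in $S^2\g$, respectively $\Lambda^2\g$. We call these eigenvalues {\it even} and {\it odd}. By (\ref{jac}) the odd ones are $-q^{-1}$ on $V$ and $-1$ on $X$. Exponents of $q$ are always read in $\mathbb F_p$.

\sect{Three strands}

For simple $Y$ the braid group $B_3$ acts on $\Hom(Y,V^{\otimes3})$. We extend scalars to an algebraic closure of the fraction field of $R$. The structure constants generate a field which embeds into $\mathbb C$, so we may use

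\st{Theorem}{{\rm(Godfard [G])} In a braided fusion category over $\mathbb C$, the representations of the pure braid groups on the spaces $\Hom(Y,Y_1\otimes\dots\otimes Y_n)$ are semisimple.}

Since the pure braid group has finite index, our $B_3$-modules are semisimple. Put $\kappa=q^{(\cas(Y)-3)/3}$. The full twist acts by $\kappa^6$. Hence
$$x=\sigma_1\sigma_2\sigma_1/\kappa^3,\qquad y=\sigma_1\sigma_2/\kappa^2$$
satisfy $x^2=y^3=1$ and $\sigma_1=\kappa y^{-1}x$.

A submodule $N$ defined over the fraction field has a reduction $\bar N\subset\Hom(Y,\g^{\otimes3})$. This is stable under $S_3$ and under $t=t_{12}$, because the spectral projections of $\sigma_1$ are defined over $R$. The eigenvalue $\pm q^{2a}$ of $\sigma_1$ on $N$ has the same multiplicity as the joint eigenvalue $(\pm1,a)$ of $(12)$ and $t$ on $\bar N$.

Let $A,B,C$ be the multiplicities of the trivial, the standard and the sign representation in $\bar N$. Then $x$ has the eigenvalues $1,-1$ with multiplicities $A+B$, $B+C$. The eigenvalues of $y$ have multiplicities $A+C$, $B$, $B$, the first belonging to $1$.

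\step{Block form} Let $M$ be any $k[S_3]$-module with an operator $t$ commuting with $(12)$, whose three conjugates $t_{ij}$ add up to a scalar $3\lambda$. For $M=\Hom(Y,\g^{\otimes3})$ we have $3\lambda=\frac12(\cas(Y)-3)$. The $(12)$-even part of $M$ is $M_A\oplus M_B$, where $M_A=M^{S_3}$ and $M_B$ lies in the standard isotypic part.

The element $\vartheta=(13)-(23)$ kills the trivial and sign parts. It exchanges the even and odd halves of the standard part, and has square $3$ there. Averaging over $S_3$ shows that the diagonal blocks of $t$ on $M_A\oplus M_B$ are
\begin{equation}\label{blocks}
\lambda\qquad\text{and}\qquad2\lambda-\tfrac13\vartheta t\vartheta\ .
\end{equation}
Let $K\in\End(M_B)$ be the product of the two other blocks. Put
\begin{equation}\label{schur}
w=(u-\lambda)(u-2\lambda),\qquad{\cal K}(u)=w-K+\tfrac13(u-\lambda)\vartheta t\vartheta\ .
\end{equation}
By Schur complements, $t$ has characteristic polynomial $(u-\lambda)^{A-B}\det{\cal K}(u)$ on the even part. The $M_B$-block of $(u-t)^{-1}$ is $(u-\lambda){\cal K}(u)^{-1}$. Note that $w$ is invariant under $u\mapsto3\lambda-u$.

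\st{Lemma 6}{The kernel of the Casimir element on $\g\otimes\g$ is $\one$.}

\pf Let $Y\neq\one$ be simple with $\cas(Y)=0$ and multiplicity $m>0$ in $\g\otimes\g$. By (\ref{jac}) all its copies lie in $S^2\g$. Here $\kappa=q^{-1}$ and $\lambda=-\frac12$. The eigenspace of $\sigma_1$ for $-q^{-1}$ has dimension $m$. Let $N$ be the submodule it generates, and let $n_1,n_2$ be the multiplicities of $q^{-1},q^{-2}$ on $N$.

By semisimplicity $-q^{-1}$ is an eigenvalue on every constituent of $N$. So there are no nonzero maps in either direction between $N$ and a module $N'$ lacking this eigenvalue. For such a pair Scott's inequality [S], applied to $\Hom(N',N)$, states
$$\sum_{g=x,\,y,\,y^{-1}x}\dim\Hom_{\langle g\rangle}(N',N)\ \leq\ \dim N'\cdot\dim N\ .$$
First let $N'$ be the character $\sigma_i\mapsto q^{-1}$. Next let $N'$ be the module
$$\sigma_1=\begin{pmatrix}q^{-2}&q^{-2}\\0&-1\end{pmatrix},\qquad\sigma_2=\begin{pmatrix}-1&0\\1&q^{-2}\end{pmatrix},$$
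on which $x$ has trace $0$ and $y$ has trace $-1$. The eigenvalue $-1$ has multiplicity $B+C-m$ on $N$. So the two inequalities read
$$n_1\leq B-A,\qquad n_2\leq A-B+m\ .$$

The space $\bar N$ contains $v=(\delta\otimes1)\iota$ for each $\iota:Y\to\g\otimes\g$. As $\iota$ is symmetric,
$$\vartheta v\ :\ z\ \mapsto\ \sum\iota(e^iz)\otimes e_i\ .$$
This is nonzero for $\iota\neq0$, because $\g$ acts nontrivially on $Y$. Also $t$ acts on it by $-1$. Hence $n_2\geq m$.

By this and (\ref{jac}), the $S_3$-span of the vectors $v$ is stable under $t$. It contains the standard representation $m$ times, and does not contain the trivial one. In the quotient of $\bar N$ by this span, the block $M_A\to M_B$ has a kernel of dimension at least $A-B+m$. There $t=-\frac12$ by (\ref{blocks}). So $n_1\geq A-B+m\geq n_2$, and $2m\leq n_1+n_2\leq m$. This is absurd. QED

\sect{The quantum dimension}

Now take $Y=\g$, so that $\kappa=q^{-2/3}$ and $\lambda=-\frac13$. Identify $\Hom(V,V^{\otimes3})$ with $\Hom(\one,V^{\otimes4})$, and its reduction with $\End(\g\otimes\g)$. By lemma 6 the eigenvalue $q^{-2}$ of $\sigma_1$ is simple, with eigenvector $e=coev\otimes coev$. So $e$ generates a simple $B_3$-module $N$.

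The kernel of $B_4\to B_3$, $\sigma_3\mapsto\sigma_1$, is generated by $\sigma_1\sigma_3^{-1}$ and $\sigma_2\sigma_1\sigma_3^{-1}\sigma_2^{-1}$ [GL]. Both fix $e$. For the second, note that $\sigma_1^{-1}\sigma_2^{-1}e$ and $\sigma_3^{-1}\sigma_2^{-1}e$ both equal the nested coevaluation. So the kernel acts trivially on $N$.

Hence $\bar N$ lies in the space $M_0$ of tensors fixed by the Klein group in $S_4$. The odd part of $M_0$ lies in $\End(\Lambda^2\g)=kI\oplus\End(X)$. It has no sign component, since $\Lambda^4\g$ has no invariants. Finally $t_{13}e=-I$, so $I\in\bar N$.

Put $b=B$. Then $C=0$, $b\geq1$, and the odd eigenvalues on $N$ are $-q^{-1}$ once and $-1$ with multiplicity $b-1$. Also $A\leq b$, since otherwise $x$ and $y$ would have a common fixed vector.

Let $\Sigma$ be the multiset of those $a\neq-1$ for which $q^{2a}$ is an even eigenvalue on $N$, together with $b-A$ further copies of $-\frac13$. It has $2b-1$ members. Write $[a]=(q^a-q^{-a})/(q-q^{-1})$.

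\st{Proposition 1}{The even eigenvalues on $N$ are simple, and $A\geq b-1$. No two members of $\Sigma\cup\{-1\}$ add up to $-1$. Furthermore
$$d=\prod_{a\in\Sigma}\frac{[a+1]}{[a]}\ .$$}

\pf Let $E=(1-x)/2$, a projection of rank $b$. On its image put $Y_1=EyE$, $Y_2=Ey^2E$ and
$${\cal M}(z)=1+z^3+2zY_1+2z^2Y_2\ .$$
From $x-zy=(1-zy)-2E$ and $(1-zy)^{-1}=(1+zy+z^2y^2)/(1-z^3)$ we get
\begin{gather}
\det(x-zy)=\pm(1-z)^{A-b}\det{\cal M}(z),\label{det}\\
2E(1-zxy)^{-1}E=1+(1-z^3){\cal M}(z)^{-1}.\label{res}
\end{gather}
In the same way $E$ maps the $z$-eigenspace of $y^{-1}x=\sigma_1/\kappa$ into $\ker{\cal M}(z)$. This map is injective, because $x$ and $y$ have no common eigenvector.

Put $z_0=-1/\kappa$. By the last remark $L={\cal M}(z_0)$ has rank at most one. Eliminating $Y_2$ gives ${\cal M}(z)=z(1-z/z_0)\,{\cal N}(z)$, where
$${\cal N}=\nu+K_1+hL,\qquad\nu=\frac1z+\frac z\kappa,\qquad K_1=2Y_1+\frac1{z_0},\qquad h=\frac1{z_0-z}-\frac1{z_0}\ .$$
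Hence $f=\det{\cal N}=F(\nu)+hF_1(\nu)$, with polynomials $F=\det(\nu+K_1)$ and $F_1=\tr(L\,\mathrm{adj}(\nu+K_1))$. Put $z_a=q^{2a}/\kappa$ and $z_*=-q^{-1}/\kappa$. By (\ref{det})
\begin{equation}\label{f}
f(z)=const\cdot\frac{(z-z_*)(z-z_{-1})\prod_{a\in\Sigma}(z-z_a)}{z^b(z-z_0)}\ .
\end{equation}

No eigenvector $n$ of $K_1$ is killed by $L$. For $b=1$ this holds because $\det{\cal M}(z_0)\neq0$. For $b\geq2$ such an $n$ would be an eigenvector of $Y_1$ and $Y_2$, and $n,yn,y^2n$ would span a proper submodule. The same holds for the transposes. Therefore $F$ and $F_1$ are coprime, and $\dim\ker{\cal N}(z)\leq1$ for $z\neq0,z_0$.

So the even eigenvalues are simple. The matrix ${\cal M}(1)=2E(1+y+y^2)E$ has rank at most $A$, whence $A\geq b-1$. If $a+a'=-1$ and $a\neq a'$, then $\nu(z_a)=\nu(z_{a'})$ and $h(z_a)\neq h(z_{a'})$. By coprimality $f$ cannot vanish at both points. The value $-\frac12$ occurs at most once. This proves the assertion on sums. In particular $0\notin\Sigma$.

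Let $P$ be the spectral projection of $\sigma_1$ onto $e$. The partial trace of $c$ is $\theta_V$, so $\tr(P\sigma_2)=q^2/d$. Thus
$$1/d=\tr(Px)=1-2\tr(PE).$$
Put $z_1=z_{-1}=\kappa^2$. We take the residue at $z_1$ of the trace of (\ref{res}), and use $f'/f=\nu'\,\tr({\cal N}^{-1})+h'F_1/f$. This gives
$$2\tr(PE)=\frac{1-z_1^3}{(1-z_1/z_0)(1+z_0z_1^2)}\Bigl(1-\frac{h'F_1}{f'}(z_1)\Bigr).$$
The first factor is $(1-\kappa^6)/((1+\kappa^3)(1-\kappa^3))=1$. So $1/d=(h'F_1/f')(z_1)$.

For $z_2=1/\kappa$ we have $\nu(z_2)=\nu(z_1)$, hence $F_1(\nu(z_1))=f(z_2)/(h(z_2)-h(z_1))$. Inserting (\ref{f}),
$$\frac1d=\frac{z_2-z_*}{z_1-z_*}\Bigl(\frac{z_1}{z_2}\Bigr)^b\prod_{a\in\Sigma}\frac{z_2-z_a}{z_1-z_a}=q\cdot q^{-2b}\prod_{a\in\Sigma}\frac{q\,[a]}{[a+1]}\ .$$
The powers of $q$ cancel. QED

\sect{The cubic equation}

It remains to bound $b$. This is done over $k$, by comparing the block forms of $\bar N$ and of $\Hom(X,\g^{\otimes3})$.

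Put $\Pi(u)=\prod_{a\in\Sigma}(u-a)$. For $f\in\End(\g\otimes\g)$ let $f_X\in\End(X)$ be its compression to $X$. Let $1_S\in M_0$ be the projection onto $S^2\g$, and put $s=t1_S$. Writing out the $4$-linear forms one finds that $\vartheta1_S$ is the projection onto $\Lambda^2\g$, and that $s=\frac12\vartheta I$.

On $\bar N_B$ the operator $-\frac23\vartheta t\vartheta$ is the projection onto $ks$, orthogonal for the trace form. So (\ref{schur}), with $w=(u+\frac13)(u+\frac23)$, gives
\begin{equation}\label{pi}
(u+1)\Pi=\Phi(w)-\tfrac12(u+\tfrac13)\Phi_1(w),\qquad\Phi=\det(w-K),\quad\frac{\Phi_1}\Phi=\frac{(s,(w-K)^{-1}s)}{(s,s)}\ .
\end{equation}
Comparing the coefficients of $u^{2b-1}$ shows
\begin{equation}\label{sum}
\textstyle\sum_{a\in\Sigma}a=\frac32-b\ .
\end{equation}

\st{Lemma 7}{All eigenvalues of $t$ on $S^2\g/\one$ lie in $\Sigma$. In particular $\Hom(X,S^2\g)=0$.}

\pf The nonzero eigenvalues occur in $\bar N$, because $s\in\bar N$. They differ from $-1$ by lemma 6.

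On the odd part of $M_0/\bar N$ we have $t=0$. By (\ref{schur}) the eigenvalues $0$ and $-1$ therefore have equal multiplicity on its even part. This multiplicity is zero by lemma 6. Since also $0\notin\Sigma$, the projection onto the kernel of $t$ in $S^2\g$, an even element of $M_0$, vanishes. QED

\medskip
Define $Q=\bigl(\vartheta\,\mathrm{adj}(w-K)\,s\bigr)_X$. This is a polynomial in $w$ with coefficients in $\End(X)$. Its degree in $w$ is at most $b-2$, since $(\vartheta s)_X=0$. By (\ref{schur}) and (\ref{pi})
\begin{equation}\label{Q}
\bigl(\vartheta(u-t)^{-1}s\bigr)_X=\frac{(u+\frac13)\,Q}{(u+1)\Pi}\ .
\end{equation}

A common root of $\Phi$ and $\Phi_1$ would give two roots of $(u+1)\Pi$ with sum $-1$. So they are coprime, and the Hankel matrix $(K^is,K^js)_{0\leq i,j<b}$ is invertible. Hence the $b-1$ coefficients of $Q$ form a basis of $\bar N\cap\End(X)$, and the trace form is nondegenerate on this space.

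\st{Lemma 8}{The function $uQ\cdot\bigl(\Pi+(u+\frac13)Q\bigr)^{-1}$ is invariant under $u\mapsto\bar u=-\frac12-u$.}

\pf Let $\iota$ and $\iota^\dagger$ be the inclusion of $X$ into $\g\otimes\g$ and the projection onto it. Put $v=(\delta\otimes1)\iota$ and $v^\dagger=\iota^\dagger([\,,]\otimes1)$. On $M=\Hom(X,\g^{\otimes3})$ we have $\lambda=-\frac16$. By (\ref{jac}) and lemma 7, $t=-\frac12vv^\dagger$ on the odd part of $M$. Put
$$\Gamma(u)=\tfrac13\,v^\dagger\vartheta(u-t)^{-1}\vartheta v\ \in\ \End(X)\otimes k(u).$$
By (\ref{schur}) we have $\Gamma=\Gamma_0+\frac12\Gamma_0\Gamma$, where $\Gamma_0/(u+\frac16)$ is invariant under $u\mapsto\bar u$. The formula for $\Gamma$ below shows that $\Gamma$ is invertible. Hence
\begin{equation}\label{inv}
(u+\tfrac16)(\Gamma^{-1}+\tfrac12)\quad\text{is invariant under }u\mapsto\bar u.
\end{equation}

To compute $\Gamma$, let $f\in M_0$ be even. Since $\vartheta v=(1+(12))(13)v$,
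$$v^\dagger\vartheta(f\otimes1)\vartheta v=4\Bigl(\sum(ad\,e_i\otimes1)\,f\,(ad\,e^i\otimes1)\Bigr)_X=-4(t_{13}f)_X=-2\bigl((t_{13}-t_{23})f\bigr)_X\ .$$
With $\tau=(13)+(23)$ one has $t_{13}-t_{23}=-\frac12(\tau t\vartheta+\vartheta t\tau)$. Here $\tau t\vartheta f\in kI$. Moreover $\tau f=2f-3f_B$, where $f_B$ is the component in $(M_0)_B$. By (\ref{blocks}), $\vartheta tf_B\equiv-\frac23\vartheta f$ modulo $kI$. Together this gives
$$v^\dagger\vartheta(f\otimes1)\vartheta v=2\bigl(\vartheta(t+1)f\bigr)_X\ .$$

Take $f=(u-t)^{-1}1_S$. Then $u(t+1)f=1_S+(u+1)(u-t)^{-1}s$. By (\ref{Q})
$$\Gamma=\frac2{3u}\Bigl(1+\frac{(u+\frac13)Q}\Pi\Bigr).$$
Substituting this, the function in (\ref{inv}) becomes
$$\tfrac32(u+\tfrac16)(u+\tfrac13)\Bigl(1-uQ\bigl(\Pi+(u+\tfrac13)Q\bigr)^{-1}\Bigr).$$
The scalar factor is invariant. QED

\st{Proposition 2}{$b\leq2$.}

\pf Suppose $b\geq3$. The even eigenvalues on $N$ are distinct, so $2b-1\leq A+b\leq p$.

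\step{Scalar solutions} By lemma 8, $Q(u)$ and $Q(\bar u)=Q(u-\frac12)$ generate the same algebra over $k(u)$. So all translates $Q(u+n)$, $n\in\mathbb F_p$, lie in one commutative algebra. As $\deg_uQ<p$, the coefficients of $Q$ lie in it too, and therefore commute.

Apply to $Q$ the characters of the $k$-algebra generated by these coefficients. Let $Q_1,\dots,Q_n$ be the distinct nonzero polynomials so obtained. Nilpotent endomorphisms have trace zero, and the trace form is nondegenerate on the span of the coefficients. Hence the $Q_j$ span all polynomials of degree at most $b-2$ in $w$. So $n\geq b-1$, and we may assume $Q_1,Q_2$ linearly independent. For $Z_j=\Pi/Q_j$ lemma 8 says
\begin{equation}\label{Z}
\frac{Z_j(u)+\frac13}u=\frac{Z_j(\bar u)+\frac13}{\bar u}\ .
\end{equation}

\step{A pencil} The ratio $(Z_j-Z_1)/(Z_2-Z_1)$ is invariant under $u\mapsto\bar u$. Being a function of $w$, it is also invariant under $u\mapsto-1-u$. These reflections generate a group of order $2p$, while the ratio has degree at most $4b-8<2p$. So it is a constant $c_j$.

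Let $\Delta$ be the least common multiple of $Q_1,Q_2$ in $k[w]$. Put $\ell_i=\Delta/Q_i$ for $i=1,2$, and $\ell=\ell_2-\ell_1$. Then $Q_j=\Delta/\ell_j$ with $\ell_j=\ell_1+c_j\ell$. The $\ell_j$ are pairwise coprime, so their product divides $\Delta$. All of them, with at most one exception, have the same degree $\epsilon=\max(\deg\ell_1,\deg\ell_2)\geq1$. Hence $(n-1)\epsilon\leq b-2$, which forces $\epsilon=1$. Thus $\deg_w\Delta\leq b-1$ and $\deg_w\ell\leq1$.

\step{Counting zeros} No two roots of $\Pi$ have sum $-1$. So each linear factor of $\Delta\in k[w]$ cancels at most one of them, and $\Pi/\Delta$ has at least $b$ zeros, counted with multiplicity. Let $a$ be such a zero, of order $o$. Then $a\neq0$ and $Z_1(a)=0$. The function $D=Z_2-Z_1=\ell\,\Pi/\Delta$ vanishes at $a$ to order at least $o$. By (\ref{Z}), $D/u$ is invariant under $u\mapsto\bar u$. There are three cases.

If $\bar a=0$, then $D$ has at least a double zero at $0$. This is impossible, since $\Pi(0)\neq0$ and $\ell$ has at most a simple zero there.

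If $\bar a\neq0,a$, then $Z_1(\bar a)=(\bar a-a)/3a\neq0$ by (\ref{Z}). So $\ell/\ell_1=D/Z_1$ vanishes at $\bar a$ to order at least $o$.

If $\bar a=a=-\frac14$, then $o=1$, since only $-\frac13$ can be repeated in $\Sigma$. But $D/u$ has even order at this fixed point. So $\ell(\bar a)=0$.

Thus $\ell\neq0$ has at least $b\geq3$ zeros, although its degree in $u$ is at most two. QED

\medskip\noindent{\it Proof of theorem 3}. If $b=2$, let $\alpha,\beta,\gamma$ be the members of $\Sigma$. If $b=1$, then $\Sigma=\{\frac12\}$ by (\ref{sum}). In this case adjoin $-\frac12$ twice, which does not change the product in proposition 1. In both cases the sum is $-\frac12$, and lemma 7 gives the cubic equation. The dimensions $d_Y$ define a character of $K(T)$. So the formula follows from proposition 1 and lemma 4. QED

\sect{Structure theorem}

\st{Lemma 9}{The set ${\cal S}_p$ is finite, and $\FP(\g)\leq\sum(p-m_i)\leq\frac52(p^2-1)$ for each of its members.}

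\pf The first inequality holds because $\FP(L_m)=\FP(L_{p-m})\leq p-m$. For the second, fix $j$ and put $s_a=|\sin(2\pi ja/p)|$. Suppose that $s_\gamma$ is the largest of $s_\alpha,s_\beta,s_\gamma$. From $\gamma+1=-\gamma-2\alpha-2\beta$ we get $s_{\gamma+1}\leq5s_\gamma$. So the $j$-th term in theorem 3 is at most
$$\frac5{s_\alpha s_\beta}\ \leq\ \frac52\bigl(s_\alpha^{-2}+s_\beta^{-2}+s_\gamma^{-2}\bigr).$$
Now sum over $j$, using $\sum_js_a^{-2}=(p^2-1)/3$.

Hence only finitely many objects of $\Ver$ occur as $\g$. The Lie brackets on a fixed object form an affine scheme of finite type. The Casimir element acts invertibly on $\g$, so $H^2(\g,\g)=0$. Thus the orbit of our bracket under the automorphism group of the object is open. There are only finitely many open orbits, and $G=\exp(\g)$. QED

\medskip
The following statement completes the proof of theorem 2. It is the counterpart of [W, theorem 6].

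\st{Theorem 5}{The reductive groups of finite type in $\Ver$ are exactly the groups
$$\Bigl(\prod_{S\in{\cal S}_p}S^{n_S}\Bigr)\rtimes H\ .$$
Here $H$ is an ordinary affine group scheme of finite type, $H^0$ is diagonalizable, and $\pi_0(H)$ has order prime to $p$. The action is given by a homomorphism $\pi_0(H)\to\prod_SAut(S)\wr\Sigma_{n_S}$, where the groups $Aut(S)$ are finite and $\Sigma_n$ denotes the symmetric group.}

\pf Let $G$ be reductive. Lemma 2, applied to its Frobenius kernel, gives $Lie(G)=Lie(G_0)\oplus\mathfrak n$. Here $\mathfrak n$ is the derived algebra of $Lie(G)$, a sum of simple ideals without trivial summands. So $\exp(\mathfrak n)$ is a normal subgroup, and it is a product of members of ${\cal S}_p$.

The map $\exp(\mathfrak n)\rtimes G_0\to G$ is an isomorphism on Harish-Chandra pairs, hence an isomorphism. The subgroup $H=G_0$ is reductive, so it has the stated form by Nagata's theorem [Na]. The ordinary automorphism group scheme of $\mathfrak n$ has Lie algebra $\Hom(\one,Der(\mathfrak n))=\Hom(\one,\mathfrak n)=0$. It is therefore finite and \'etale, and $H$ acts through $\pi_0(H)$.

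Conversely, for a group of the stated form the functor of invariants is a composite of exact functors. QED

\st{Corollary 2}{The Lie algebras of the members of ${\cal S}_7$ are $\mathfrak{sl}(L_2)$ and $\mathfrak{sl}(L_3)$.}

\pf Both occur [CEO2, \S4]. By lemmas 2 and 3 any other one has the form $\g=L_3\oplus(L_5\otimes W)$, with $L_3$ acting canonically. Since $L_5\otimes L_5=\one\oplus L_3$, the bracket on $L_5\otimes W$ has values in $L_3$. It is determined by the nondegenerate symmetric form which the Killing form induces on $W$.

Suppose $a\in W$ is not isotropic and $a'\neq0$ is orthogonal to $a$. Then the Jacobi identity for $L_5a$, $L_5a$, $L_5a'$ has exactly one nonzero term. Hence $\dim W\leq1$, and the bracket is unique up to isomorphism. QED

\sect{References}
{\small\parindent0pt\parskip5pt

[CEO1] Coulembier K., Etingof P., Ostrik V., On Frobenius exact symmetric tensor categories, Ann. of Math. 197 (2023)

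[CEO2] Coulembier K., Etingof P., Ostrik V., Asymptotic properties of tensor powers in symmetric tensor categories, arXiv:2301.09804

[D] Deligne P., Cat\'egories tensorielles, Moscow Math. J. 2 (2002)

[Dr] Drinfeld V., Quasi-Hopf algebras, Leningrad Math. J. 1 (1990)

[E] Etingof P., On Vafa's theorem for tensor categories, Math. Res. Lett. 9 (2002)

[EH] Etingof P., Hu S., Chevalley--Eilenberg cohomology of linearly reductive Lie algebras in the Verlinde category, arXiv:2608.01576

[ENO] Etingof P., Nikshych D., Ostrik V., On fusion categories, Ann. of Math. 162 (2005)

[EOV] Etingof P., Ostrik V., Venkatesh S., Computations in symmetric fusion categories in characteristic $p$, arXiv:1512.02309

[G] Godfard P., Semisimplicity of conformal blocks, arXiv:2507.06318

[GL] Gorin E., Lin V., Algebraic equations with continuous coefficients and some problems of the algebraic theory of braids, Mat. Sbornik 78 (1969)

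[Na] Nagata M., Complete reducibility of rational representations of a matric group, J. Math. Kyoto Univ. 1 (1961)

[N] Newton J., Small Lie algebras in the Verlinde category, arXiv:2608.10585

[S] Scott L., Matrices and cohomology, Ann. of Math. 105 (1977)

[V1] Venkatesh S., Harish-Chandra pairs in the Verlinde category in positive characteristic, arXiv:1909.11240

[V2] Venkatesh S., Representations of general linear groups in the Verlinde category, arXiv:2203.03158

[Vo] Vogel P., Algebraic structures on modules of diagrams, J. Pure Appl. Algebra 215 (2011)

[W] Weissauer R., Semisimple algebraic tensor categories, arXiv preprint (2009)

[We] Westbury B., Invariant tensors and diagrams, Int. J. Mod. Phys. A 18, suppl. (2003)
}
\end{document}
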